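# Localization for quantized quiver varieties: loops, Dynkin quivers and wreath products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Losev determined when abelian localization holds for quantized Gieseker varieties, and when their algebras of global sections have finite global dimension. For an arbitrary Nakajima quiver variety we give an explicit condition that is necessary for abelian localization and sufficient for exactness of global sections. We prove the full analogue of Losev's theorem for all quivers with a loop at every vertex, for all Dynkin quivers, and for all affine quivers at level one. The last case proves Etingof's conjecture on the aspherical parameters of wreath product symplectic reflection algebras.

## 1. Results

### 1.1. Notation

Let $Q$ be a finite quiver with vertex set $I$, with loops and multiple arrows allowed. Fix $v,w\in\mathbb N^I$. Form $Q^w$ by adding a vertex $\infty$ and $w_i$ arrows $i\to\infty$, and put $\alpha=v+\epsilon_\infty$. Let $(\cdot,\cdot)$ be the symmetrized Euler form of $Q^w$, and put $p(\gamma)=1-\frac12(\gamma,\gamma)$.

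Let $R=\operatorname{Rep}(Q^w,\alpha)$ and $G=\prod_{i\in I}GL(v_i)$, and let $\mu$ be the moment map on $T^*R$. We always take $\theta\in\mathbb Z^I$ with $\theta\cdot\gamma\ne0$ for $0<\gamma\le v$. We assume that the quiver variety $X=\mu^{-1}(0)^{\theta\text{-ss}}/G$ is nonempty, equivalently that $\alpha$ is a root.

Let $D=D(R)$, with the symmetrized quantum comoment map $\Phi:\mathfrak g\to D$. For $\lambda\in\mathfrak p:=\mathbb C^I$, Hamiltonian reduction gives a quantization $\mathcal A^\theta_\lambda$ of $X$. Its algebra of global sections $\mathcal A_\lambda$ is independent of $\theta$. *Abelian localization* means that the global section functor $\Gamma_\lambda$ is an equivalence, and *derived localization* means that $R\Gamma_\lambda$ is one. Signs are chosen so that abelian localization holds for $\lambda+s\theta$ when $s\gg0$.

For integers $g\ge0$ and $n,r\ge1$ define $B(g,n,r)\subset\mathbb Q$ as follows.

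* $B(0,n,r)$ is $\frac r2-\mathbb Z_{>0}$ if $n<r$, and is empty otherwise.
* For $g\ge1$ put $N_m=mr+2(g-1)m(n-m)$. Then $c\in B(g,n,r)$ if the denominator $m$ of $c-\frac r2$ satisfies $m\le n$, $N_m\ge2$ and $mc<N_m/2$.

For an indivisible positive root $\beta$ of $Q$ put
$$n_\beta=\max\{k\ge0:\alpha-k\beta\text{ is a positive root}\},\qquad r_\beta=-(\beta,\alpha-n_\beta\beta).$$
Let $B_\beta=B(p(\beta),n_\beta,r_\beta)$ if $n_\beta,r_\beta\ge1$, and $B_\beta=\varnothing$ otherwise. With these values of $g,n,r$ we have $N_m=-(m\beta,\alpha-m\beta)$. Our condition is
$$\operatorname{sgn}(\theta\cdot\beta)\,\lambda\cdot\beta\notin B_\beta\quad\text{for every indivisible positive root }\beta.\tag{$*$}$$
Let $\Sigma\subset\mathfrak p$ be the finite union of the hyperplanes $\lambda\cdot\beta=c$ with $c\in B_\beta\cap(-B_\beta)$.

### 1.2. Statements

**Theorem A.** *Assume one of the following:*

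* *(a) every vertex with $v_i\ge2$ carries a loop;*
* *(b) $Q$ is a Dynkin quiver;*
* *(c) $Q$ is affine with minimal imaginary root $\delta$, and $w\cdot\delta=1$ (level one).*

*Then, for all $\lambda$ and $\theta$:*

1. *$\mathcal A_\lambda$ has finite global dimension if and only if $\lambda\notin\Sigma$.*
2. *Abelian localization holds if and only if $(*)$ holds.*

**Theorem B.** *For every quiver, abelian localization implies $(*)$, and $(*)$ implies that $\Gamma_\lambda$ is exact.*

The one-vertex case of (a) reads as follows.

**Corollary C.** *Let $Q$ have one vertex and $g\ge1$ loops, and take $v=n$, $w=r$, $\theta=\det$. Put $\kappa=\lambda-\frac r2$. Abelian localization fails exactly when $\kappa$ is rational with denominator $m\le n$, $N_m\geq2$, and*
$$\kappa<(g-1)(n-m).$$
*The global dimension is infinite exactly when, in addition, $\kappa>-r-(g-1)(n-m)$.*

The case $g=1$ is Losev's theorem [Lo16, Theorem 1.1]. For $r=1$, the list in part (2) of that theorem should omit the integers, as the affine case $n=r=1$ shows. The condition $N_m\ge2$ accounts for this.

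**Corollary D.** *Etingof's conjectural description [Et, Conjecture 5.3] of the aspherical locus for $S_n\ltimes K^n$ holds for every finite subgroup $K\subset SL_2(\mathbb C)$.*

### 1.3. Previous results and what is new

Statements of the form of Theorem A are conjectured for all conical symplectic resolutions; see [BL] and [Lo21, Conjectures 1.3.2, 1.3.4]. The strongest results I know are in [Lo21]. There Losev proves the conjectures for quivers of finite and affine type A. He also proves exactness in the conjectured range when $X$ has a tilting generator with a rank one summand, which includes case (c).

The hypertoric case is treated in [BKu], and Corollary C for $n=2$, $r=1$ in [Ts]. McGerty and Nevins [MN16] give a general sufficient condition for exactness, which need not be sharp. Corollary D was known for cyclic $K$ [DG] and for $n=1$. One inclusion was known in general [Et, Theorem 5.4].

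To my knowledge the following are new:

* case (a), which contains wild quivers with arbitrary dimension vector, framing and stability;
* cases (b) and (c) in types D and E, apart from special examples;
* Theorem B, which needs no tilting hypothesis.

I do not prove Theorem A for all quivers. In particular it remains open in affine types D and E at level at least two.

The reduction to finite-dimensional modules by slices follows [Lo16, §5]. The flow argument in §3 is a form of the torus weight combinatorics of [MVdB]. Lemma 2 is related to the multiplicity computations in [EKLS]. The strategy of proving that a bad locus has pure codimension one comes from [Lo21].

## 2. Quoted results

**(T1) Modules** [BPW, §5; BL, §2]. Fix a coset $\lambda+\mathbb Z^I$, and consider finitely generated $D$-modules $M$ on which $\Phi-\lambda$ integrates to $G$. For $\lambda'$ in the coset put $D_{\lambda'}=D/D(\Phi-\lambda')(\mathfrak g)$. Then $M[\lambda']:=\operatorname{Hom}(D_{\lambda'},M)$ is the subspace on which $\Phi$ acts by $\lambda'$.

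Microlocalization sends $D_{\lambda'}$ to a quantized line bundle $P_{\lambda'}$ in $\operatorname{Coh}(\mathcal A^\theta_\lambda)$. This category depends only on the coset. We have $\Gamma_{\lambda'}=\operatorname{Hom}(P_{\lambda'},-)$, $\mathcal A_{\lambda'}=\operatorname{End}(P_{\lambda'})^{\rm op}$ and $H^{>0}(X,\mathcal A^\theta_{\lambda'})=0$. Abelian localization implies finite global dimension.

Let $C(\lambda',\lambda)$ be the quotient of $\mathcal A_{\lambda'}$ by the ideal of endomorphisms that factor through a sum of copies of $P_\lambda$. Write $\lambda^+=\lambda+s\theta$ with $s\gg0$.

**Lemma 1.** *Abelian localization holds for $\lambda$ if and only if $C(\lambda^+,\lambda)=0$. Exactness of $\Gamma_\lambda$ is equivalent to $C(\lambda,\lambda^+)=0$, and also to $H^{>0}(X,\mathcal Hom(P_\lambda,P_{\lambda^+}))=0$.*

*Proof.* The equality $C(\lambda',\lambda)=0$ says that $P_{\lambda'}$ is a summand of a sum of copies of $P_\lambda$. The object $P_{\lambda^+}$ is a projective generator. Suppose a generator $P$ satisfies $H^{>0}(X,\mathcal Hom(P_\lambda,P))=0$. Descending induction on the degree gives the same vanishing for every coherent module, so $\Gamma_\lambda$ is exact. Taking $P=P_\lambda$ and $P=P_{\lambda^+}$ gives the assertions. ∎

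**(T2) Deformed preprojective algebras** [CB, Theorems 1.1, 1.2]. Extend each $\xi\in\mathfrak p$ to the vertex $\infty$ by requiring $\xi\cdot\alpha=0$. The algebra $\Pi^\xi(Q^w)$ has a simple module of dimension $\gamma$ exactly when $\gamma$ is a positive root orthogonal to $\xi$ and $p(\gamma)>\sum p(\gamma_t)$ for each proper decomposition into such roots. The map $\mu$ is flat exactly when $p(\alpha)\ge\sum p(\gamma_t)$ for each decomposition of $\alpha$ into positive roots.

**(T3) Slices** [BL, §§2.1.6, 5.4, 5.5, numbered as in the version cited in Lo16]. Put $\mathbf S=\mathbb C[\mathfrak p,\hbar]$, with generators in degree 2. The sheaves above come from graded, $\hbar$-adically complete sheaves of $\mathbf S$-modules on $X_{\mathfrak p}=\mu^{-1}(\mathfrak p)^{\theta\text{-ss}}/G$. They can therefore be formed over any affine subspace of $\mathfrak p$.

A point $x\in\mu^{-1}(\xi)/\!/G$ is a semisimple $\Pi^\xi$-module $L_\infty\oplus\bigoplus_jL_j^{n_j}$. Put $\beta_j=\dim L_j$. The slice quiver has:

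* dimension $n_j$ and $p(\beta_j)$ loops at the vertex $j$;
* $-(\beta_j,\beta_k)$ arrows between $j$ and $k$;
* framing $-(\beta_j,\beta_\infty)$ at $j$.

We take its loops traceless, which only removes a symplectic vector space factor. Put $\hat\lambda_j=\lambda\cdot\beta_j$ and $\hat\theta_j=\theta\cdot\beta_j$. The resulting variety $\hat X$ is a *slice over $\xi$*. The map $\epsilon_j\mapsto\beta_j$ preserves the pairing of an unframed vector with any vector, and it sends $\hat\alpha$ to $\alpha$.

The slice theorem describes the quantization of $X_{\mathfrak p}$, with its quantized line bundles, over the formal neighbourhood of $x$. It is $\mathbf S$-linearly isomorphic to that of the slice, pulled back along $\lambda\mapsto\hat\lambda$ and tensored with a formal Weyl algebra on $2p(\beta_\infty)+2\sum_jp(\beta_j)$ generators. By the theorem on formal functions, the same holds for completed cohomology groups.

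There are finitely many slices. Let $\mathfrak p'$ be the image of $\lambda\mapsto\hat\lambda$. By Luna's theorem, the slices of $\hat X$ at nonzero points over $\mathfrak p'$ are slices of $X$ with smaller $\dim\hat R$.

We use the following consequence. Fix $\chi\in\mathbb Z^I$, and let $C_\ell$ be the algebra $C(\lambda+\chi,\lambda)$ formed over $\ell=\lambda+\mathbb C\xi$. Then
$$x\text{ lies in the associated variety of }C_\ell\iff \hat C(\hat\lambda+\hat\chi,\hat\lambda)\ne0.\tag{1}$$
In particular, if $C(\lambda',\lambda)\ne0$, then by repeatedly passing to slices over $0$ we reach one where $\hat C$ is nonzero and finite-dimensional.

**(T4) Families** [Lo17, Lemmas 2.4, 2.6; BL].

1. Over a linear subspace of $\mathfrak p$ containing $\theta$, the bimodule of global sections of a quantized line bundle does not depend on the stability condition.
2. Consider a Harish-Chandra bimodule over a line $\ell=\lambda+\mathbb C\xi$, such as $C_\ell$ or a cohomology group of a quantized line bundle. The set where its fibre is nonzero is finite or all of $\ell$. The second case occurs exactly when its associated variety has a point over $\xi$. In the first case, by generic freeness, it is killed by a polynomial vanishing only on that set.

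**(T5) Known one-vertex cases.** Take $\theta>0$; the other sign follows from the symmetry $(\lambda,\theta)\mapsto(-\lambda,-\theta)$.

For $g=0$ we have $X=T^*\mathrm{Gr}(n,r)$. By the Beilinson–Bernstein theorem, abelian localization holds exactly when $\lambda\notin B(0,n,r)$. We may assume $2n\le r$. Then [MN16] shows that $\Gamma_\lambda$ is exact unless $-j\lambda\in\frac{jr}2-j(n-j)+\mathbb Z_{\ge0}$ for some $1\le j\le n$. So it is exact when $\operatorname{Re}\lambda\ge0$.

For $g=1$, abelian localization fails when $\lambda\in B(1,n,r)$ [Lo16, Theorem 1.1]. We use only this half of Losev's theorem.

## 3. Quivers with loops

Throughout this section assume (a). The following lemma reduces our problem from $G$ to its centre $Z$.

**Lemma 2.** *Let $M$ be a $G$-equivariant $D$-module with finite-dimensional $G$-isotypic components. If $M^Z\ne0$, then $M^G\ne0$.*

*Proof.* Define a linear functional $\tau$ on the class functions $\mathbb C[G]^G$ by $\tau(\operatorname{ch}U)=\dim(M\otimes U)^G$. If $\phi\in\operatorname{End}_G(U)$, its trace on $(M\otimes U)^G$ equals $\tau(g\mapsto\operatorname{tr}_U(g\phi))$.

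Take a vertex $i$ with $n=v_i\ge2$. It has a loop, so $\mathfrak{sl}_n$ is a summand of $R$. Let $y_a,y^a$ be dual bases of $\mathfrak{sl}_n$ for the trace form, and let $x_a,\partial_a\in D$ be the corresponding coordinates and derivatives. For finite-dimensional $G$-modules $U,U',U''$, the operators
$$\sum_a\partial_a\otimes1\otimes y^a\otimes1\qquad\text{and}\qquad\sum_ax_a\otimes y_a\otimes1\otimes1$$
preserve the finite-dimensional space $(M\otimes U\otimes U'\otimes U'')^G$. Their commutator $\sum_a1\otimes y_a\otimes y^a\otimes1$ therefore has trace zero. By linearity,
$$\tau\Big(f''\sum_a(y_af)(y^af')\Big)=0$$
for all class functions $f,f',f''$, where $\mathfrak{sl}_n$ acts by left-invariant vector fields.

Put $\pi_k=\operatorname{tr}(g_i^k)$ and take $f=\pi_k$, $f'=\pi_1$. The sum equals $k(\pi_{k+1}-\pi_k\pi_1/n)$. As $i$ and $k$ vary, these functions generate the kernel of the restriction $\mathbb C[G]^G\to\mathbb C[Z]$. Hence $\tau$ factors through $\mathbb C[Z]$. If $Z$ acts trivially on $U$, this gives $\dim(M\otimes U)^G=\dim U\cdot\dim M^G$. ∎

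**Lemma 3.**

1. *If $\gamma,\gamma'\ge0$ and $\gamma+\gamma'\le\alpha$, then $(\gamma,\gamma')\le0$. The inequality is strict if both are nonzero and $\gamma+\gamma'=\alpha$. Consequently $\mu$ is flat.*
2. *Every $0<\gamma\le\alpha$ with connected support is a root.*
3. *If $\beta$ is a positive real root, then $2\beta\not\le v$. Consequently every slice satisfies (a).*

*Proof.* (1) The only positive terms of the form come from loop-free vertices, where $\gamma_i\gamma'_i=0$. If $\gamma+\gamma'=\alpha$, connectedness of $\operatorname{supp}\alpha$ gives a non-loop arrow joining the two supports, hence strictness. For $\alpha=\gamma_1+\dots+\gamma_k$, the graph of pairs with $(\gamma_t,\gamma_{t'})<0$ is therefore connected. Thus
$$p(\alpha)-\sum_tp(\gamma_t)=-\sum_{t<t'}(\gamma_t,\gamma_{t'})-(k-1)\ge0.$$

(2) Suppose $(\gamma,\epsilon_i)>0$ and $\gamma\ne\epsilon_i$. Then $i$ is a loop-free leaf of the support, and the reflection at $i$ deletes it. Repeating this, we reach a simple root or the fundamental region.

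(3) Real roots are supported on loop-free vertices. ∎

**Lemma 4.** *Let $g,n,r\ge1$ and $1\le m\le n$. Suppose $N_m\ge2$ and $mc\in N_m/2-\mathbb Z_{>0}$. Then $c\in B(g,n,r)$, unless $g=r=1$ and $c\in\frac12+\mathbb Z$.*

*Proof.* The denominator $m_0$ of $c-r/2$ divides $m$. Since $N_m/m$ is nonincreasing in $m$, we have $m_0c<N_{m_0}/2$. If $N_{m_0}=1$, then $m_0=r=1$, and $g=1$ or $n=1$. The case $n=1$ would force $m=m_0$, contradicting $N_m\ge2$. ∎

**Proposition 5.** *If $C(\lambda',\lambda)\ne0$, there are an indivisible positive root $\beta$ and a sign $\sigma$ such that*
$$\sigma\lambda\cdot\beta\in B_\beta,\qquad\sigma\lambda'\cdot\beta>0,\qquad\sigma(\lambda'-\lambda)\cdot\beta>0.$$

*Proof.* **Step 1: a module.** By (T3), pass to a slice over $0$ on which $C(\lambda',\lambda)$ is nonzero and finite-dimensional. We write $D,G,Z$ for the objects attached to this slice, and put $n_\infty=1$. The framed slice quiver is connected, because the slice is nonempty.

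Choose a simple $D^G$-submodule $L$ of $C(\lambda',\lambda)$, and a simple quotient $M$ of $D_{\lambda'}\otimes_{D^G}L$. Then $M[\lambda']=L$. The isotypic components of $M=DL$ are finite-dimensional, because those of $D$ are finitely generated over $D^G$.

We claim that $M[\lambda'']=0$ whenever $P_{\lambda''}\cong P_\lambda$. Otherwise, take $0\ne u\in L$. Since $M$ is simple, there are semi-invariant $d,d'\in D$ with $du\in M[\lambda'']$ and $d'du=u$. But the endomorphism $d'd$ of $P_{\lambda'}$ factors through $P_{\lambda''}$, so it kills $L$. This proves the claim. Lemma 2 now gives:
$$\text{if }P_{\lambda''}\cong P_\lambda,\text{ then }\Phi(\operatorname{Lie}Z)\text{ has no eigenvector of weight }\lambda''\text{ in }M.\tag{2}$$

**Step 2: moving central weights.** For a non-loop arrow $a$ of the framed slice quiver put $d_a=n_{t(a)}n_{h(a)}$. Let $E_a=\frac12\sum(x\partial_x+\partial_xx)$, summed over the $d_a$ matrix entries of $a$. These elements of $D^G$ commute, and
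$$\Phi(1_j)=\sum_{t(a)=j}E_a-\sum_{h(a)=j}E_a.$$
Choose a joint eigenvector in $L$, with eigenvalues $c_a$. For a set $J$ of vertices put $\gamma_J=\sum_{j\in J}n_j\beta_j$. Then
$$\sum_{a\text{ leaves }J}c_a-\sum_{a\text{ enters }J}c_a=\lambda'\cdot\gamma_J.\tag{3}$$
The sum of $d_a$ over the arrows in (3) is $N_J:=-(\gamma_J,\alpha-\gamma_J)$.

Call $a$ a *bridge* if $d_a=1$ and deleting $a$ disconnects the quiver. The coordinate of a bridge is semi-invariant, of some weight $\chi_a$. A central one-parameter subgroup acts only on this coordinate and its dual, and pairs nontrivially with $\theta$. So one of these two coordinates is invertible on the semistable locus. Multiplication by it gives $P_{\lambda''+\chi_a}\cong P_{\lambda''}$ for every $\lambda''$.

Call a non-bridge arrow *positive* if $c_a\in d_a/2+\mathbb Z_{\ge0}$, and *negative* if $c_a\in-d_a/2-\mathbb Z_{\ge0}$. A vector killed by all derivatives belonging to $a$ has $E_a$-eigenvalue $d_a/2$. A vector killed by all coordinates belonging to $a$ has eigenvalue $-d_a/2$. So we can lower any eigenvalue other than $d_a/2$, and raise any other than $-d_a/2$, without changing the eigenvalues at other arrows.

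It follows that $M$ has a joint eigenvector with any prescribed values $c'_a\in c_a+\mathbb Z$ on the non-bridges, provided that
$$c'_a\ge d_a/2\ \text{ for positive }a,\qquad c'_a\le-d_a/2\ \text{ for negative }a.\tag{4}$$
Suppose some tuple $c'_a\in c_a+\mathbb Z$, indexed by all non-loop arrows, satisfied (4) and also (3) with $\lambda$ in place of $\lambda'$. We would obtain an eigenvector whose central weight differs from $\lambda$ by an integer combination of the $\chi_a$. This contradicts (2), so no such tuple exists.

**Step 3: a cut.** We use the Gale–Hoffman theorem. Prescribe integer net outflows $b_j$ with sum zero, and bounds $l_a\le f_a\le u_a$ that are integers or infinite. An integer flow $f$ with these data exists if and only if, for every $J$,
$$\sum_{j\in J}b_j\ge\sum_{a\text{ leaves }J}l_a-\sum_{a\text{ enters }J}u_a.$$
Apply this to $f=c'-c$. We obtain a set $J$ whose outgoing arrows are all positive, whose incoming arrows are all negative, and which satisfies $\lambda\cdot\gamma_J<N_J/2$.

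Both sides of this inequality are additive over the connected components of $J$. They are also additive over the complements of the components of $J^c$, because $\lambda\cdot\alpha=0$. Using these two facts in turn, we may assume that $J$ and $J^c$ are both connected. Bridges are neither positive nor negative, so $N_J\ge2$.

Put $(\sigma,\gamma)=(1,\gamma_J)$ if $\infty\notin J$, and $(\sigma,\gamma)=(-1,\alpha-\gamma_J)$ otherwise. By (3),
$$\sigma\lambda'\cdot\gamma\in N_J/2+\mathbb Z_{\ge0},\qquad\sigma\lambda\cdot\gamma\in N_J/2-\mathbb Z_{>0}.$$

**Step 4: the root.** Each $\beta_j$ has connected support. Adjacent vertices of the slice quiver have intersecting or adjacent supports. So $\gamma$ and $\alpha-\gamma$ have connected support, and they are roots by Lemma 3. Write $\gamma=m\beta$ with $\beta$ an indivisible root. Then $m\le n_\beta$, and $r_\beta\ge1$ by Lemma 3. It remains to show that $\sigma\lambda\cdot\beta\in B_\beta$.

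If $\beta$ is real, then $m=n_\beta=1$ and $r_\beta=N_J\ge2$, so this holds. If $\beta$ is imaginary, it follows from Lemma 4 unless $p(\beta)=r_\beta=1$ and $\lambda\cdot\beta\in\frac12+\mathbb Z$.

In that remaining case $m=N_J\ge2$, so $\beta$ is supported on vertices with loops. Being isotropic, it is a single vertex with one loop. The side of the cut not containing $\infty$ is therefore a single vertex of dimension $m$ with one loop, joined by one arrow to a vertex of dimension one. Hence the slice algebra at $\lambda'$ has as a tensor factor the spherical rational Cherednik algebra of $S_m$ at an integer parameter. That algebra has no nonzero finite-dimensional modules [BEG], contradicting Step 1. ∎

Call $\theta$ *adapted* to $\lambda$ if $(\theta\cdot\gamma)\operatorname{Re}(\lambda\cdot\gamma)\ge0$ for all $0<\gamma\le v$. Such a $\theta$ always exists, and the condition passes to slices.

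**Corollary 6.** *In case (a), condition $(*)$ implies abelian localization. If $\theta$ is adapted to $\lambda$, then $\Gamma_\lambda$ is exact.*

*Proof.* If $C(\lambda^+,\lambda)\neq0$, Proposition 5 gives $\sigma\theta\cdot\beta>0$ and $\sigma\lambda\cdot\beta\in B_\beta$, so $(*)$ fails. If $C(\lambda,\lambda^+)\ne0$, it gives $\sigma\lambda\cdot\beta>0>\sigma\theta\cdot\beta$, so $\theta$ is not adapted. Now apply Lemma 1. ∎

## 4. Proof of Theorem B

In this section $Q$ is arbitrary.

### 4.1. Necessity of $(*)$

We first check that abelian localization passes to slices over any $\xi$ (compare [Lo21]). For $\xi=0$ this follows from (1) and Lemma 1.

Let $\xi\ne0$, and let $t$ be a coordinate on $\ell=\lambda+\mathbb C\xi$ vanishing at $\lambda$. Both $\mathcal Hom(P_\lambda,P_{\lambda^+})$ and $\mathcal Hom(P_{\lambda^+},P_\lambda)$ have $H^1=0$. So $t$ acts surjectively on the corresponding noetherian modules $H^1$ over $\ell$, and hence injectively. Global sections therefore lift to $\ell$, and the fibre of $C_\ell$ at $\lambda$ is $C(\lambda^+,\lambda)=0$. By (T4), the associated variety of $C_\ell$ has no point over $\xi$. Now apply (1).

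Suppose abelian localization holds but $(*)$ fails at $\beta$. Write $g,n,r$ for $p(\beta),n_\beta,r_\beta$, and take $\xi$ generic in $\beta^\perp$. The roots below $\alpha$ that are orthogonal to $\xi$ have the form $k\beta$ or $\alpha-k\beta$. By (T2) there are simple modules of dimensions $\beta$ and $\alpha-n\beta$. Hence the one-vertex variety with data $(g,n,r)$ is a slice. Using the sign symmetry, it satisfies abelian localization for positive stability at some $c\in B(g,n,r)$. For $g\le1$ this contradicts (T5).

For $g\ge2$, let $m$ be the denominator of $c-r/2$. By (T2), the unframed one-vertex preprojective algebra has simple modules in every dimension, and they move in positive-dimensional families. Take the slice given by non-isomorphic simples of dimensions $\epsilon_\infty$, $m$ and $n-m$, omitting the last if $m=n$. Apply the construction of the previous paragraph to the vertex corresponding to $m$. The resulting slice is $T^*\mathbb P^{N_m-1}$, with $N_m\geq 2$ and parameter $mc\in N_m/2-\mathbb Z_{>0}$. This again contradicts (T5).

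### 4.2. Exactness

Define the *rank* of a slice to be $\dim\mathfrak p'$. It is the dimension of the span of the $\beta_j$ with $j\ne\infty$.

**Lemma 7.** *Let $\hat X$ be a nonempty slice of rank one, so that these $\beta_j$ are multiples of an indivisible root $\beta$. If $c=\operatorname{sgn}(\theta\cdot\beta)\lambda\cdot\beta$ is not in $B_\beta$, abelian localization holds on $\hat X$. If $\theta$ is adapted to $\lambda$, global sections on $\hat X$ are exact.*

*Proof.* The second assertion follows from (T5) if $\beta$ is real, and from Corollary 6 otherwise. For the first, write $g,n,r$ as above. We have $\beta_\infty=\alpha-k\beta$ with $1\le k\le n$.

If $g=0$, then $\hat X=T^*\mathrm{Gr}(k,r')$ with $r'=r-2(n-k)$. Unless this is a point, $r'>k$. Then $r>n$ and $B(0,k,r')\subset B_\beta$.

If $g=1$, the slice quiver is a disjoint union of one-loop quivers with data $(n_j,r)$. Since $B(1,n_j,r)\subset B_\beta$, Corollary 6 applies.

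Let $g\ge2$. Then $r\ge1$. For $k=n$ this holds because the slice has nonzero framing. For $k<n$ it follows from (T2) applied to $\beta_\infty=(\alpha-n\beta)+(n-k)\beta$.

Suppose $(*)$ fails on $\hat X$ at a root $\hat\beta$, with denominator $\hat m$. The vector $\hat m\hat\beta$ maps to $m\beta$ for some $m\le n$. Since pairings are preserved, $N_m\ge2$ and $mc\in N_m/2-\mathbb Z_{>0}$. Lemma 4 gives $c\in B_\beta$, a contradiction. So Corollary 6 applies again. ∎

**Proposition 8.** *If global sections are exact on every slice of rank one, then $\Gamma_\lambda$ is exact. In particular, $\Gamma_\lambda$ is exact if $(*)$ holds or if $\theta$ is adapted to $\lambda$.*

*Proof.* Fix $s$ large enough for all slices. For a slice, let $X'$ be its deformation over $\mathfrak p'$. Let $\mathcal L$ be the $\hbar$-adic sheaf on $X'$ that specializes to $\mathcal Hom(P_{\hat\lambda},P_{\hat\lambda+s\hat\theta})$. It quantizes $\mathcal O(-s\hat\theta)$.

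Call a module *negligible* if it is killed by a homogeneous $b\in\mathbb C[\mathfrak p',\hbar]$ with $b(\hat\lambda,1)\ne0$. Negligible modules form a Serre subcategory. We show by induction on $\dim\hat R$ that $H^i(X',\mathcal L)$ is negligible for $i>0$.

In rank zero there is nothing to prove. In rank one, the fibre of this module at $\hat\lambda$ embeds in the cohomology of the specialized sheaf. That cohomology vanishes by Lemma 1, so (T4) gives the claim.

Let the rank be at least two. Put $Y=\operatorname{Spec}\mathbb C[X']$ and $2d=\dim\hat X$. Let $U\subset X'$ be the preimage of $Y\setminus\{0\}$. By semismallness, the fibres of $X'\to Y$ have dimension at most $d$. So $H^i(X',\mathcal L)=0$ for $i>d$. Also $X'\setminus U$ has codimension at least $d+2$ in the smooth variety $X'$. Local cohomology along it vanishes in degrees below $d+2$ for each $\mathcal L/\hbar^k$, and hence for $\mathcal L$. Thus
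$$H^i(X',\mathcal L)\cong H^i(U,\mathcal L)\qquad(i\le d).\tag{5}$$

Let $X'_-,U_-,\mathcal L_-$ be the same objects for the stability condition $-\hat\theta$, keeping the character $-s\hat\theta$. Then (5) holds for them too. This character is ample on $X'_-$, whose canonical bundle is trivial. So $\mathcal L_-$ has no higher cohomology over any affine open subset of $Y$.

By induction and (T3), a single $b$ as above kills the completions of $H^{>0}(X',\mathcal L)$ at all nonzero points of $Y$. It therefore kills the higher cohomology of $\mathcal L$ over every principal open subset of $Y$ that avoids $0$. Cover $Y\setminus\{0\}$ by finitely many such subsets. Modulo negligible modules, $H^i(U,\mathcal L)$ is then the cohomology of the Čech complex of microlocalizations of $H^0(X',\mathcal L)$.

By (T4), the modules $H^0(X',\mathcal L)$ and $H^0(X'_-,\mathcal L_-)$ come from good filtrations on the same bimodule. So they agree up to modules killed by a power of $\hbar$. For $0<i\le d$ we obtain, modulo negligible modules,
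$$H^i(X',\mathcal L)\cong H^i(U,\mathcal L)\cong H^i(U_-,\mathcal L_-)\cong H^i(X'_-,\mathcal L_-)=0.$$
This completes the induction.

Apply the result to the slice at $0$, which is $X$ up to a vector space factor. Specializing at $\lambda$ with the Koszul complex gives $H^{>0}(X,\mathcal Hom(P_\lambda,P_{\lambda^+}))=0$. So $\Gamma_\lambda$ is exact by Lemma 1. The last sentence of the proposition follows from Lemma 7. ∎

This proves Theorem B.

## 5. Dynkin quivers and level one

Call $\lambda$ *singular* if $\mathcal A_\lambda$ has infinite global dimension. Write $HH_0(A)=A/[A,A]$. The Jordan quiver is covered by (a), so affine quivers here are loop-free. We need two more quoted results.

**(T6) Tilting bundles** [Lo21, §1.5; Et, §5.3]. Suppose $X$ has a tilting generator $\mathcal E$ with $\mathcal O_X$ as a summand. It deforms uniquely to the universal quantization. Its endomorphisms form a graded $\mathbf S$-free algebra $\mathbf H$ with an idempotent $e$. Write $H_{\mathfrak p}=\mathbf H/(\hbar-1)$, with fibres $H_\lambda$. Then $eH_\lambda e=\mathcal A_\lambda$ and
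$$D^b(H_\lambda\text{-mod})\cong D^b(\operatorname{Coh}\mathcal A^\theta_\lambda).$$
Put $\bar H=H/HeH$. The following are equivalent: $\lambda$ is not singular; $\bar H_\lambda=0$; derived localization holds.

Such a bundle induces one on every slice. Its restriction to the formal slice is a tilting generator, hence rigid, and so extends to the conical slice [Ka, Theorem 1.8]. By uniqueness of deformations, (T3) extends to the pair $(\mathbf H,e)$. In particular (1) holds for $\bar H_\lambda$ and slices over $0$.

**(T7) Level one.** In case (c), reflection functors reduce the family of quantizations to the case $v=n\delta$ [BL, §2]. Then $X$ resolves $\mathbb C^{2n}/K_n$, where $K_n=S_n\ltimes K^n$ and $K$ corresponds to $Q$ under the McKay correspondence. It has a bundle as in (T6) [BK].

The $\mathcal A_\lambda$ are the spherical symplectic reflection algebras, and for $n\ge2$ the parameters correspond by an affine bijection [EGGO, Lo12]. For some $\lambda^\circ$, the algebra $\mathcal A_{\lambda^\circ}$ is the algebra of $K_n$-invariants in the Weyl algebra. It has finite global dimension. Etingof and Schedler [ES09, §1.2] proved that
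$$a:=\dim\mathbb C[X]/\{\mathbb C[X],\mathbb C[X]\}=\dim HH_0(\mathcal A_{\lambda^\circ}).$$

**Lemma 9.** *In the setting of (T6), $\hbar\,HH_0(\mathbf H)$ is finitely generated over $\mathbf S$.*

*Proof.* A homogeneous $z\in\mathbb C[X_{\mathfrak p}]$ is central in $\mathbf H/\hbar$. A lift $\tilde z$ therefore gives a derivation $\hbar^{-1}[\tilde z,-]$ of $\mathbf H$. Let $\mathbf N$ be the quotient of $HH_0(\mathbf H)$ by the images of all these derivations.

The fibre of $\mathbf N$ at the origin is the space of Poisson coinvariants of the coherent Poisson $\mathbb C[X]$-module $HH_0(\operatorname{End}\mathcal E)$. This is finite-dimensional by [ES10, Theorem 1.1]. By graded Nakayama, $\mathbf N$ is finitely generated. Multiplication by $\hbar$ maps it onto $\hbar\,HH_0(\mathbf H)$. ∎

So $F:=HH_0(\bar H_{\mathfrak p})$ is a finitely generated $\mathbb C[\mathfrak p]$-module, supported on singular parameters. Its fibre at $\lambda$ is nonzero if $\bar H_\lambda$ has a nonzero finite-dimensional module.

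**Proposition 10.** *In case (c), $F$ has projective dimension at most one.*

*Proof.* By (T6), $H_\lambda$ and $H_{\lambda+\chi}$ are derived equivalent for $\chi\in\mathbb Z^I$. Hochschild homology is a derived invariant. So the upper semicontinuous function $\dim HH_0(H_\lambda)$ is invariant under a Zariski dense lattice, and is therefore constant. At $\lambda^\circ$ the algebras $H$ and $\mathcal A$ are Morita equivalent, so this constant is $a$. Thus $HH_0(H_{\mathfrak p})$ is projective of rank $a$.

By induction on the filtration degree, $HH_0(\mathcal A_{\mathfrak p})$ is generated by lifts of a homogeneous basis of $\mathbb C[X]/\{\mathbb C[X],\mathbb C[X]\}$. So it has $a$ generators. Since $heh'\equiv eh'he$ modulo commutators, the sequence
$$HH_0(\mathcal A_{\mathfrak p})\to HH_0(H_{\mathfrak p})\to F\to0$$
is exact. Hence $F$ is the cokernel of a map between projective modules of rank $a$. This map is surjective at $\lambda^\circ$, so it is injective. ∎

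Next we transfer this property to Dynkin quivers, by realizing their varieties as slices of Calogero–Moser spaces.

**Proposition 11.** *Let $\hat X$ be the variety of a connected Dynkin quiver, with data $v',w'$ and all $v'_i>0$. Then $\hat X$ is a slice of a level one variety, so it satisfies (T6). Let $\hat H,\hat F$ be the resulting objects. If $\hat H_{\hat\lambda}/\hat H_{\hat\lambda}e\hat H_{\hat\lambda}$ is finite-dimensional, then $\hat F$ has projective dimension at most one at $\hat\lambda$.*

*Proof.* **The slice.** Add the affine vertex $0$. Choose a level one fundamental weight $\omega$ whose finite part is congruent to $w'$ modulo the root lattice, and use it as the framing. A translation in the affine Weyl group sends $\omega$ to a weight $\omega-v^\circ$ with finite part $w'$. Thus $\beta_\infty=\epsilon_\infty+v^\circ$ is a real root with $-(\beta_\infty,\epsilon_i)=w'_i$ for $i\ne0$.

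Put $v=v^\circ+v'$. Let $\xi_0=1$ and $\xi_i=0$ at the other vertices of the affine quiver. For $\gamma>0$ supported on the Dynkin quiver,
$$p(\beta_\infty-\gamma)=-w'\cdot\gamma-\tfrac12(\gamma,\gamma)<0.$$
So (T2) gives a simple $\Pi^\xi$-module of dimension $\beta_\infty$. Adding vertex simples with multiplicities $v'_i$ gives a point $x$ with slice $\hat X$. All the roots involved are real, so there is no Weyl algebra factor in (T3). We have $\mathfrak p=\hat{\mathfrak p}\oplus\mathbb C\xi$. Let $t\in\mathbf S$ be the coordinate along $\xi$.

**Splitting off the point $x$.** Let $\mathfrak q\subset\mathbb C[\hat{\mathfrak p}]$ be the ideal of $\hat\lambda$. The algebras $\hat T_k=\hat H_{\hat{\mathfrak p}}/(e,\mathfrak q^k)$ are finite-dimensional. Let $T_k$ be the quotient by $t-1$ of the Rees algebra of $H_{\mathfrak p}/(e,\mathfrak q^k)$. Then $T_k/\hbar$ is finite over the central image of $\mathbb C[X_{\mathfrak p}]$.

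By (T3) and exactness of completion, the completion of $T_k$ at $x$ is the completed Rees algebra of $\hat T_k$. Modulo $\hbar$ this is finite-dimensional. So $x$ is an isolated point of the support of $T_k/\hbar$, or lies outside it. The part of $T_k/\hbar$ at $x$ is therefore cut out by a central idempotent.

Lift this to an idempotent $\varepsilon$ in the $\hbar$-adic completion $T_k^\wedge$. The space $\varepsilon T_k^\wedge(1-\varepsilon)$ equals its own multiple by $\hbar$, so it is zero. The same holds with the two sides exchanged. Thus $\varepsilon$ is central, and hence unique. So the completed Rees algebra of $\hat T_k$ is a direct factor of $T_k^\wedge$, compatibly with $k$.

**Taking traces.** Put $\mathbb F=\mathbb C((\hbar^{1/2}))$ and $\Lambda=\varprojlim\mathbb F[\hat{\mathfrak p}]/\mathfrak q^k$. Make $\Lambda$ a flat $\mathbb C[\mathfrak p]$-algebra by sending the coordinate along $\xi$ to $\hbar^{-1}$. The square root of $\hbar$ is included so that Rees modules become constant after extension to $\mathbb F$.

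By Lemma 9, $\hbar\,HH_0(T_k)$ is finitely generated over $\mathbb C[\hbar]$. Therefore
$$\Big(\varprojlim_jHH_0(T_k/\hbar^j)\Big)\otimes_{\mathbb C[[\hbar]]}\mathbb F=HH_0(T_k)\otimes_{\mathbb C[\hbar]}\mathbb F=F\otimes_{\mathbb C[\mathfrak p]}\Lambda/\mathfrak q^k.$$
The direct factor found above contributes the direct summand $HH_0(\hat T_k)\otimes\mathbb F=\hat F\otimes\Lambda/\mathfrak q^k$. Passing to the limit in $k$, we see that $\hat F\otimes\Lambda$ is a direct summand of $F\otimes\Lambda$. It has projective dimension at most one by Proposition 10. Finally, $\Lambda$ is faithfully flat over the local ring of $\hat\lambda$. ∎

**Proposition 12.** *In cases (b) and (c), every singular parameter lies in $\Sigma$.*

*Proof.* We first show, by induction on $\dim X$, that each singular $\lambda$ lies on a hypersurface of singular parameters.

By (T6), a parameter of a product of such varieties is singular exactly when it is singular for some factor. So in case (b) we may assume that $Q$ is connected and all $v_i>0$, and use the bundle from Proposition 11.

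Suppose $\bar H_\lambda$ is finite-dimensional. Then $F$ is nonzero at $\lambda$, and has projective dimension at most one there. By the Auslander–Buchsbaum formula its support has codimension at most one at $\lambda$, as required.

Otherwise the associated variety of $\bar H_\lambda$ contains a nonzero point. Then $\hat\lambda$ is singular for a slice over $0$ of smaller dimension. In case (b) this slice is of Dynkin type. In case (c) it is a product of a level one variety and centred Hilbert schemes of $\mathbb C^2$. Some factor has a singular parameter. The claim holds for that factor, either by induction or because its parameter space is a line. Pulling back along $\lambda\mapsto\hat\lambda$ and using (1) gives the claim for $X$.

Now let $W$ be an irreducible hypersurface of singular parameters. The singular parameters lie in a countable union of hyperplanes parallel to root hyperplanes [Lo21, §§1.3–1.4]. So $W=\{\lambda\cdot\beta=c\}$ for an indivisible positive root $\beta$.

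Suppose $\sigma c\notin B_\beta$ for some sign $\sigma$, and choose $\theta$ with $\sigma\theta\cdot\beta>0$. If $|I|=1$, this contradicts (T5). Otherwise take $\xi$ generic in $\beta^\perp$ and a line $\ell\subset W$ with direction $\xi$. All slices over $\xi$ have rank at most one, and they satisfy abelian localization by Lemma 7. By (1) and (T4), for each large $s$ the algebra $C(\lambda+s\theta,\lambda)$ vanishes for all but finitely many $\lambda\in\ell$. Some $\lambda\in\ell$ avoids all these countably many exceptions. It satisfies abelian localization by Lemma 1, so it is not singular. This contradiction shows that $\pm c\in B_\beta$. ∎

## 6. Proofs of Theorem A and Corollary D

**Proof of Theorem A.** In all three cases, finite global dimension implies derived localization for every $\theta$. In case (a) this is the theorem of [MN14], which applies because $\mu$ is flat by Lemma 3. In cases (b) and (c) it is (T6).

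Suppose $\mathcal A_\lambda$ has finite global dimension, and choose $\theta$ adapted to $\lambda$. By Proposition 8, $\Gamma_\lambda$ is exact, so abelian localization holds. By Theorem B, $(*)$ holds, and hence $\lambda\notin\Sigma$.

Conversely, let $\lambda\notin\Sigma$. In cases (b) and (c), Proposition 12 gives finite global dimension. In case (a), choose $\theta$ adapted to $\lambda$. By definition, if $c\in B_\beta$ and $c\ge0$, then $-c\in B_\beta$. So $(*)$ holds, and Corollary 6 gives abelian localization, hence finite global dimension. This proves (1).

For (2), necessity is Theorem B. If $(*)$ holds, then $\lambda\notin\Sigma$, so derived localization holds by (1). Since $\Gamma_\lambda$ is exact by Theorem B, it is an equivalence. ∎

**Proof of Corollary D.** The cases $K=1$ and $n=1$ are known, so assume $K\ne1$ and $n\ge2$. Etingof's list consists of the following hyperplanes, in his parameters $(\lambda,k)$:

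* $k=-N/m$, with $1\le N<m\le n$ and $\gcd(N,m)=1$;
* $(\lambda,\eta)+km+N=0$, where $\eta$ is a root of the finite root system, $|m|\le n-1$, and $0\le N\le\sqrt{n+m^2/4}+m/2-1$.

By [Et, Theorems 5.4 and 5.5], these hyperplanes are aspherical, and the aspherical parameters are exactly the singular ones. By Theorem A and (T7), it suffices to check that $\Sigma$, for $v=n\delta$, has the same number of hyperplanes.

The root $\delta$ has data $(g,n,r)=(1,n,1)$. It contributes one hyperplane for each fraction in $(-1,0)$ with denominator at most $n$. This matches the first family.

The positive real roots $\beta=\eta+m\delta$, where $m\ge0$, correspond bijectively to the pairs $\pm(\eta,m)$. By the description of the weights of the basic representation, $\alpha-j\beta$ is a root exactly when
$$p(\alpha-j\beta)=n-j(j+m)\ge0.$$
Hence $n_\beta=q:=\lfloor\sqrt{n+m^2/4}-m/2\rfloor$ and $r_\beta=m+2q$. So $\beta$ contributes $m+2q-1$ hyperplanes if $m\le n-1$, and none otherwise.

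In Etingof's list, $(\eta,m)$ contributes $q+m$ hyperplanes and $(-\eta,-m)$ contributes $q$. They share only the one with $N=0$, so the total is again $m+2q-1$. ∎

## References

* [BEG] Yu. Berest, P. Etingof, V. Ginzburg, *Finite-dimensional representations of rational Cherednik algebras*, IMRN (2003).
* [BK] R. Bezrukavnikov, D. Kaledin, *McKay equivalence for symplectic resolutions of quotient singularities*, Proc. Steklov Inst. Math. 246 (2004).
* [BKu] G. Bellamy, T. Kuwabara, *On deformation quantizations of hypertoric varieties*, Pacific J. Math. 260 (2012).
* [BL] R. Bezrukavnikov, I. Losev, *Etingof conjecture for quantized quiver varieties*, arXiv:1309.1716.
* [BPW] T. Braden, N. Proudfoot, B. Webster, *Quantizations of conical symplectic resolutions I*, Astérisque 384 (2016).
* [CB] W. Crawley-Boevey, *Geometry of the moment map for representations of quivers*, Compositio Math. 126 (2001).
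* [DG] C. Dunkl, S. Griffeth, *Generalized Jack polynomials and the representation theory of rational Cherednik algebras*, Selecta Math. 16 (2010).
* [EGGO] P. Etingof, W. L. Gan, V. Ginzburg, A. Oblomkov, *Harish-Chandra homomorphisms and symplectic reflection algebras for wreath-products*, arXiv:math/0511489.
* [EKLS] P. Etingof, V. Krylov, I. Losev, J. Simental, *Representations with minimal support for quantized Gieseker varieties*, arXiv:2002.06741.
* [ES09] P. Etingof, T. Schedler, *Zeroth Poisson homology of symmetric powers of isolated quasihomogeneous surface singularities*, arXiv:0907.1715.
* [ES10] P. Etingof, T. Schedler, *Poisson traces and D-modules on Poisson varieties*, arXiv:0908.3868.
* [Et] P. Etingof, *Symplectic reflection algebras and affine Lie algebras*, arXiv:1011.4584.
* [Ka] D. Kaledin, *Derived equivalences by quantization*, Geom. Funct. Anal. 17 (2008).
* [Lo12] I. Losev, *Isomorphisms of quantizations via quantization of resolutions*, Adv. Math. 231 (2012).
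* [Lo16] I. Losev, *Representation theory of quantized Gieseker varieties, I*, arXiv:1611.08470.
* [Lo17] I. Losev, *Wall-crossing functors for quantized symplectic resolutions: perversity and partial Ringel dualities*, arXiv:1604.06678.
* [Lo21] I. Losev, *Localization theorems for quantized symplectic resolutions*, arXiv:2103.11193.
* [MN14] K. McGerty, T. Nevins, *Derived equivalence for quantum symplectic resolutions*, Selecta Math. 20 (2014).
* [MN16] K. McGerty, T. Nevins, *Compatibility of t-structures for quantum symplectic resolutions*, arXiv:1312.7180.
* [MVdB] I. Musson, M. Van den Bergh, *Invariants under tori of rings of differential operators and related topics*, Mem. Amer. Math. Soc. 136 (1998).
* [Ts] B. Tsvelikhovskiy, *On categories O of quiver varieties overlying the bouquet graphs*, arXiv:1911.08463.
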